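\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\bW}{\mathbf W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Susp}{\operatorname{Susp}}
\numberwithin{equation}{section}

\title[Isomorphism of extensions of hyperbolic flows]
{An isomorphism theorem for abelian extensions of hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

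\begin{document}

\begin{abstract}
We prove an Ornstein isomorphism theorem for $\R^d$ and $\Z^d$ extensions of flows.
Suppose that two extensions satisfy conditional forms of the mixing local limit theorem and of the
central limit theorem with a polynomial rate. Then they are equivariantly isomorphic exactly when they have
the same entropy, drift and covariance. The hypotheses hold for aperiodic H\"older extensions of Axiom~A flows
and for Sinai billiards with finite horizon. We deduce that the planar periodic Lorentz gas with finite horizon is
isomorphic, as an infinite measure preserving flow, to planar Brownian motion.
\end{abstract}

\maketitle

\section{Introduction}

Limit theorems show that a chaotic flow resembles a random process. In finite measure, Ornstein's theory
\cite{O74} turns the resemblance into an isomorphism: mixing hyperbolic flows are Bernoulli, and so they are
classified by their entropy. However, this classification says nothing about transport. The position of a diffusing
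particle is a cocycle over the flow, and recording it leads to a noncompact group extension
with an infinite invariant measure. Dolgopyat and N\'andori \cite{DN20} proved the mixing local central limit theorem
(MLCLT) for a large class of hyperbolic flows, and interpreted it as mixing of such an extension. Our aim is to
go from mixing to the analogue of the Bernoulli property.

The closest isomorphism theorems that we know of are the following.

(i) Geodesic flows on hyperbolic surfaces \cite{OW73}, mixing Anosov flows with Gibbs measures \cite{Ra74} and Sinai billiards
\cite{GO74} are Bernoulli.

(ii) Weakly mixing extensions of Bernoulli shifts by a given \emph{compact} group are Bernoulli, and entropy
classifies them equivariantly \cite{Ru78, Ru83}.

(iii) Aperiodic recurrent random walks on $\Z$ with finite seventh moment are isomorphic as infinite measure
preserving maps, and there is a similar result on $\Z^2$ \cite{AK94}. These isomorphisms are not required to commute with translations.

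We show that for noncompact abelian extensions, the entropy and the data appearing in the MLCLT form a complete
set of invariants. Let $\Phi$ be a flow on a probability space $(X,\mu)$ and let $\alpha$ be a cocycle with values in
$V=\R^{d_1}\times\Z^{d_2}$. For example, $\alpha(x,t)$ may be an ergodic integral, or the displacement in an abelian cover. The
extension is
\begin{equation}\label{ext}
\tilde\Phi^t(x,v)=(\Phi^tx,\,v+\alpha(x,t)).
\end{equation}
Suppose that $\alpha(\cdot,t)$ is approximately Gaussian with mean $tb$ and covariance $t\Sigma$, both globally and locally
(the precise hypotheses are in Section \ref{sechyp}). Theorem \ref{thmclass} says that two such extensions are conjugate
by a measure preserving map commuting with $V$ if and only if they have the same triple
$$(h_\mu(\Phi),\ b,\ \Sigma).$$
If the conjugacy need not commute with $V$, then in the recurrent case neither the entropy nor the covariance survives, apart from a
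normalization of the measure.
By Theorem \ref{thmBM}, the flow \eqref{ext} is then isomorphic to the time shift of Brownian motion.
For the periodic Lorentz gas, this means that there is a one-to-one, stationary, measure preserving coding of
almost all billiard trajectories by planar Brownian paths. All these isomorphisms are merely measurable.

The almost sure invariance principle \cite{MN09, G10} also compares $\alpha$ with Brownian motion, but it provides
only a coupling, and its error grows with time. For an equivariant isomorphism, the error has to be a coboundary and each
trajectory has to determine the other. We obtain the first property from a dyadic construction. As in \cite{KMT75}, all scales are
used, but here each step changes the coupling only on an event of small probability. So any prescribed local behavior is almost preserved.
This flexibility lets us obtain the second property by the Baire category method of Burton and Rothstein
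(see \cite{BKS00}), after multiplying both systems by white noise. We then cancel the noise in the spirit of Thouvenot
\cite{T08}, using Austin's relative weak Pinsker theorem \cite{Au18}.

Section \ref{secres} contains the abstract hypotheses and results. The dyadic coupling is built in Section \ref{seccoup},
the category argument is given in Section \ref{secbaire}, and the noise is removed in Section \ref{seccancel}.
In Section \ref{sectower} we check the hypotheses for flows modelled by Young towers. No Diophantine condition and no rate of mixing for
the flow is needed there. Section \ref{secex} treats Axiom~A flows and Sinai billiards.

\section{Local limit theorem and isomorphism}\label{secres}

\subsection{Definitions}

\begin{notation}
\begin{enumerate}
\item $V=\R^{d_1}\times\Z^{d_2}\subset\R^d$, where $d=d_1+d_2\ge1$, and $u_V$ is Lebesgue times counting measure.
For $z\in\R^d$, the point $[z]\in V$ is obtained by rounding down the last $d_2$ coordinates.
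\item $|z|_*=\min(1,|z|)$.
\item $d_{TV}(\rho,\rho')=\sup_A|\rho(A)-\rho'(A)|$, and $d_{BL}(\rho,\rho')$ is the supremum of $|\rho(f)-\rho'(f)|$ over
$1$-Lipschitz $f$ with $|f|\le1$.
\item $\mathcal N(m,\Sigma)$ is the Gaussian law. Given $b$ and a positive definite $\Sigma$, we denote by $\fg_\ell$ the image of
$\mathcal N(\ell b,\ell\Sigma)$ under $z\mapsto[z]$.
\end{enumerate}
\end{notation}

Translating $\fg_\ell$ by $w\in V$ changes it by at most $C|w|/\sqrt\ell$ in total variation.
Any closed subgroup of $\R^d$ with compact quotient takes the above form in suitable linear coordinates. The choice of coordinates
affects $\fg_\ell$ only by $o(1)$ in total variation, which will be immaterial.

\begin{definition}
A $V$-system $\bX=(X,\mu,\Phi,\alpha)$ consists of an ergodic Borel flow on a standard probability space and a Borel map
$\alpha:X\times\R\to V$ with $\alpha(x,t+s)=\alpha(x,t)+\alpha(\Phi^tx,s)$. Its entropy $h(\bX)$ is the entropy of $\Phi^1$.
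It is isomorphic to $\bY=(Y,\mu',\Psi,\beta)$, written $\bX\cong\bY$, if there are an isomorphism of flows $\pi:X\to Y$ and a measurable $u:X\to V$
such that for every $t$ and almost every $x$,
$$\beta(\pi x,t)=\alpha(x,t)+u(\Phi^tx)-u(x).$$
\end{definition}

Equivalently, $(x,v)\mapsto(\pi x,v+u(x))$ conjugates the two extensions \eqref{ext}.

Two special systems will be used. The \emph{white noise} $\bB$ is the time shift acting on the increments of countably many
independent two-sided Brownian motions. The product $\bX\times\bB$ is given the cocycle of $\bX$.
The \emph{Brownian system} $\bW=\bW(V,b,\Sigma)$ lives on the paths $W$ of a two-sided Brownian motion with drift $b$ and covariance
$\Sigma$, where $W(0)$ is uniform in $\{0\}^{d_1}\times[0,1)^{d_2}$ and independent of the increments. We put
$$\alpha(W,t)=[W(t)],\qquad \Phi^tW=W(t+\cdot)-[W(t)].$$
The extension of $\bW$ is the time shift of Brownian motion with Lebesgue initial distribution.

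\subsection{Assumptions}\label{sechyp}

Consider the following conditions on a $V$-system.

\begin{enumerate}
\item[{\bf (H1)}] (\emph{The past}) There is a Borel map $p$ from $X$ to a standard Borel space $\Omega$ such that, for $t\ge0$,
$p(\Phi^{-t}x)$ and $\alpha(x,-t)$ are Borel functions of $(p(x),t)$. The maps $p\circ\Phi^t$, $t\in\R$, generate the $\sigma$-algebra.
Moreover, $\sup_{|t|\le1}|\alpha(\cdot,t)|$ is bounded by an integrable function.
\end{enumerate}

We write $\mu_\omega$ for the conditional measure given $p(x)=\omega$, and $d\omega$ for $p_*\mu$. Functions on $\Omega$ are also
regarded as functions on $X$. Since $p(\Phi^tx)$ determines all of its earlier values, it is a stationary Markov process.

\begin{enumerate}
\item[{\bf (H2)}] (\emph{CLT with a rate}) There are $b\in\R^d$, a positive definite $\Sigma$ and $\gamma\in(0,1/2]$ such that for $t\ge1$,
$$\int d_{BL}\left(\text{law of }\frac{\alpha(\cdot,t)-tb}{\sqrt t}\text{ under }\mu_\omega,\ \mathcal N(0,\Sigma)\right)d\omega\le Ct^{-\gamma}.$$
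\item[{\bf (H3)}] (\emph{Conditional MLCLT}) For every Borel $f:\Omega\to\R^m$, every $\eps>0$ and all large $\ell$, there are random
variables $x,x^*,\zeta$ on one probability space, with laws $\mu,\mu,\fg_\ell$, such that $p(x),x^*,\zeta$ are independent and for all $t\ge0$,
$$\E\,\big|\big(f(\Phi^{\ell+t}x)-f(\Phi^tx^*),\ \alpha(x,\ell+t)-\zeta-\alpha(x^*,t)\big)\big|_*\le\eps .$$
\end{enumerate}

Like the MLCLT of \cite{DN20}, condition {\bf (H3)} says that the initial point, the final point and the unnormalized displacement become
independent, and that the displacement is locally Gaussian. It is integrated over the position, but it
involves the whole past and the whole future.

\begin{lemma}\label{lembasic}
The system $\bW$ satisfies {\bf (H1)}--{\bf (H3)}. If $\bX$ satisfies them, then so does $\bX\times\bB$, with the same constants in {\bf (H2)},
and $h(\bX)>0$.
\end{lemma}

\begin{proof}
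For $\bW$ let $p$ be the restriction to negative times. For $\bX\times\bB$ add the past increments of the noise to $p$. Then
{\bf (H1)} and {\bf (H2)} are clear. In {\bf (H3)} we may always replace $f$ by a function close to it in probability, because both
$x$ and $x^*$ have the invariant law.

For $\bW$, we can thus assume that $f$ depends on $W|_{[-K,0]}$. Given $p(W)$, the paths $W(\ell+\cdot)$ and $\zeta+W^*(\cdot)$
have equally distributed increments on $[-K,\infty)$. Given these increments too, the law of each path at $0$ is within $o(1)$ of
$\mathcal N(\ell b,\ell\Sigma)$ in total variation. So the paths can be made equal on $[-K,\infty)$ with probability $1-o(1)$.

For $\bX\times\bB$, we can assume that $f$ depends only on a function $f_1:\Omega\to\Z$ and on the noise in $[-K,0]$. Apply {\bf (H3)} to $f_1$ with $\ell>K$.
Let the noise of $x^*$ equal that of $\Phi^\ell x$ on $[-K,\infty)$, and sample it independently before time $-K$.

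If the entropy were zero, every finite partition would be measurable with respect to its own past. Then $p\circ\Phi^n$, and hence $\alpha(\cdot,n)$, would be a function of $p$
for all $n\geq 1$, contrary to {\bf (H2)}.
\end{proof}

\subsection{Results}

\begin{theorem}\label{thmclass}
Two $V$-systems satisfying {\bf (H1)}--{\bf (H3)} are isomorphic if and only if they have the same entropy (finite or infinite), the same
$b$ and the same $\Sigma$.
\end{theorem}

\begin{theorem}\label{thmBM}
Assume {\bf (H1)}--{\bf (H3)}, $b=0$ and $d\le2$. Then the flow \eqref{ext} with the measure $(\det\Sigma)^{-1/2}\mu\times u_V$ is isomorphic to the
time shift of two-sided standard Brownian motion in $\R^d$ with Lebesgue initial distribution.
\end{theorem}

The main step is the following special case of Theorem \ref{thmclass}.

\begin{proposition}\label{propstable}
If $\bX$ and $\bY$ satisfy {\bf (H1)}--{\bf (H3)} with the same $V$, $b$ and $\Sigma$, then $\bX\times\bB\cong\bY\times\bB$.
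\end{proposition}

\section{From the CLT to a coupling on all scales}\label{seccoup}

In this section $\bX$ and $\bY$ satisfy {\bf (H1)} and {\bf (H2)} with the same $V,b,\Sigma,\gamma$. Pasts of $\bY$ are denoted by $\omega'\in\Omega'$.

A \emph{state} is a triple $s=(\omega,\omega',v)\in\Omega\times\Omega'\times V$. Let $I$ be a compact time interval. An \emph{$I$-coupling from $s$} is a joint law
of the two pasts at the end of $I$, whose marginals are the transition probabilities from $\omega$ and from $\omega'$ at the beginning of $I$.
The two final pasts determine the increments $\alpha_I$ and $\beta_I$ of the cocycles over $I$. The final state has last coordinate
$v+\alpha_I-\beta_I$, and it determines the states at all earlier times. We denote the last coordinate at time $t$ by $v_t$.

All couplings below depend measurably on $s$ and on the other parameters, since they are built from disintegrations and maximal couplings.
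Null sets of $\omega$ or of $\omega'$ can be ignored, because each of the two processes will be stationary.

\begin{lemma}\label{lemcoup}
There is $C_1$, depending only on the constants in {\bf (H2)}, with the following property. Let $N\ge1$, $A\ge1$, $a>0$ and $r=N^{(1-\gamma)/2}$. Let
$I_j=[t_j,t_{j+1}]$, $j\ge0$, have lengths in $[N,N+1]$. Let $\Theta_j$ be a Borel function of the state at time $t_{j+1}$, with values in the
unit ball of $(\R^m,\|\cdot\|_\infty)$. Suppose that for all $j$ and $s=(\omega,\omega',v)$ there is an $I_j$-coupling from $s$ with
\begin{equation}\label{base}
\|\E\Theta_j\|_\infty+2\,\E|v_{t_{j+1}}/r|_*\le e_j(\omega)+e_j'(\omega')+\frac{A|v|}{\sqrt N},
\end{equation}
where $e_j,e_j'\ge0$ and $\int e_j\,d\omega+\int e_j'\,d\omega'\le a$. Then for every $k$ there is a coupling of $\mu$ and $\mu'$ such that, with $v_{t_0}=0$,
$$\Big\|\E\,2^{-k}\sum_{j<2^k}\Theta_j\Big\|_\infty\le a+C_1AN^{-\gamma/2}.$$
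\end{lemma}

\begin{proof}
Put $n_k=2^kN$, $\rho_k=n_k^{-\gamma/2}$ and $r_k=\rho_k\sqrt{n_k}$. Then $r_0=r$ and $r_k$ increases. The intervals $I=[t_{i2^k},t_{(i+1)2^k}]$ are said to have level $k$.
Their lengths lie in $[n_k,2n_k]$. Let $\Theta_I$ be the average of the $\Theta_j$ with $I_j\subset I$.

A \emph{noisy coupling} over such an $I$ is an $I$-coupling together with two vectors $\xi,\xi'$ of law $\mathcal N(0,r_k^2\,\mathrm{Id})$, where $\xi$ is independent of the
final past of $\bX$, and $\xi'$ is independent of the final past of $\bY$. It \emph{succeeds} on the event
\begin{equation}\label{success}
v+\alpha_I+\xi=\beta_I+\xi',
\end{equation}
and fails otherwise. Let $D_I(s)$ be the total variation distance between the laws of the two sides of \eqref{success}. It does not depend on the coupling.

\emph{Step 1: a bound for $D_I$.} For any Borel set $E$, the function $z\mapsto\mathbb P(|I|b+\sqrt{|I|}\,z+\xi\in E)$ has Lipschitz constant $O(1/\rho_k)$.
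Let $\delta_I(\omega)$ be the total variation distance from the law of $\alpha_I+\xi$ to $\mathcal N(|I|b,|I|\Sigma+r_k^2\,\mathrm{Id})$. By {\bf (H2)},
$\int\delta_I\,d\omega\le Cn_k^{-\gamma}/\rho_k=C\rho_k$. The same holds for the analogous quantity $\delta'_I$. Thus, for some $C_0=C_0(\Sigma)$,
\begin{equation}\label{Dbound}
D_I(s)\le\delta_I(\omega)+\delta_I'(\omega')+\frac{C_0|v|}{\sqrt{n_k}},\qquad \int\delta_I\,d\omega+\int\delta_I'\,d\omega'\le C\rho_k .
\end{equation}
Since $A\geq 1$, we may assume that $A\ge13C_0$ at the cost of increasing $C_1$.

\emph{Step 2: recoupling.} Suppose that a noisy coupling fails with probability $q$. We claim that it can be changed, on the failure event only, to a
noisy coupling which fails with probability $D_I(s)$. Such a change moves $\E\Theta_I$ by at most $2q$.

Restrict the coupling to the failure event. Let $m$ and $m'$ be the resulting distributions of the two pairs (final past, noise). Both have mass $q$.
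Let $\kappa$ and $\kappa'$ be their images under the two sides of \eqref{success}. The success event contributes equally to the laws of these sides. Therefore
$\kappa-\kappa'$ is the difference of the full laws, and its positive part has mass $D_I(s)$. Take a maximal coupling of $\kappa$ and $\kappa'$, and lift it to a coupling
of $m$ and $m'$ by disintegration. This proves the claim.

\emph{Step 3: induction.} We show that for each $I$ of level $k$ and each $s$ there is a noisy coupling which fails with probability $D_I(s)$ and satisfies
\begin{equation}\label{induct}
\|\E\Theta_I\|_\infty\le e_I(\omega)+e'_I(\omega')+\frac{A|v|}{\sqrt{n_k}},\qquad \int e_I\,d\omega+\int e'_I\,d\omega'\le a_k,
\end{equation}
where $e_I,e_I'\geq 0$, $a_0=a$ and $a_{k+1}=a_k+CA\rho_k$.

For $k=0$ take the given coupling. Conditionally on both pasts, choose Gaussian $\xi,\xi'$ so that $\xi'-\xi=v_{t_{j+1}}$ with probability at least $1-|v_{t_{j+1}}/r|_*$.
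Then recouple and use \eqref{base}.

Now let $I$ have level $k+1$, with first half $J$ and second half $J'$. Run the noisy coupling over $J$ from $s$, and let $s_1=(\omega_1,\omega_1',v_1)$ be the final state.
Then run the noisy coupling over $J'$ from $s_1$. Add one and the same independent vector of law $\mathcal N(0,(r_{k+1}^2-r_k^2)\mathrm{Id})$ to both noises of the second stage.
The result is a noisy coupling over $I$, and it succeeds exactly when the second stage does.

The first stage fails with probability $q_1=D_J(s)$. When it succeeds, $v_1$ is the difference of its two noises. Hence
$\E(|v_1|;\text{ success})\le2\sqrt d\,r_k$. By \eqref{Dbound} and \eqref{induct}, the failure probability $q_2$ of the second stage and the mean of $\Theta_{J'}$ satisfy
\begin{align*}
q_2&\le q_1+\E\delta_{J'}(\omega_1)+\E\delta'_{J'}(\omega_1')+2\sqrt d\,C_0\rho_k,\\
\|\E\Theta_{J'}\|_\infty&\le q_1+\E e_{J'}(\omega_1)+\E e'_{J'}(\omega_1')+2\sqrt d\,A\rho_k .
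\end{align*}
After recoupling over $I$, the failure probability is $D_I(s)$, and the new mean of $\Theta_I$ has norm at most
$$\tfrac12\|\E\Theta_J\|_\infty+\tfrac12\|\E\Theta_{J'}\|_\infty+2q_2 .$$
Insert the bounds above, and use \eqref{Dbound} for $q_1$. The terms containing $v$ add up to
$$\Big(\frac A2+\frac{5C_0}2\Big)\frac{|v|}{\sqrt{n_k}}\le\frac{A|v|}{\sqrt{2n_k}}=\frac{A|v|}{\sqrt{n_{k+1}}}.$$
Every other term is a function of $\omega$ alone or of $\omega'$ alone. Indeed, $\E e_{J'}(\omega_1)$ involves only the first marginal, and by stationarity its integral
equals that of $e_{J'}$. The remaining expectations are similar. The integrals of all these terms add up to at most $a_k+CA\rho_k$. This completes the induction.

Finally, $\sum_k\rho_k\le CN^{-\gamma/2}$. Apply \eqref{induct} to $[t_0,t_{2^k}]$ with $v=0$ and with independent stationary $\omega,\omega'$.
After time $t_{2^k}$, continue each trajectory according to its conditional measure.
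\end{proof}

\section{From couplings to isomorphisms}\label{secbaire}

In this section we prove Proposition \ref{propstable}. To shorten the notation, $\bX$ and $\bY$ now stand for the two products with white noise.
They satisfy {\bf (H1)}--{\bf (H3)} by Lemma \ref{lembasic}.

\subsection{The space of joinings}

Consider the flow
$$\Xi^t(x,y,v)=(\Phi^tx,\ \Psi^ty,\ v+\alpha(x,t)-\beta(y,t)).$$
Identify $X$ and $Y$ with $[0,1]$ as Borel spaces. Let $\cM$ be the set of measures on $X\times Y\times V$ whose first two marginals are bounded by $\mu$ and $\mu'$.
It is compact and metrizable in the vague topology.

A \emph{test function} is a function $H(f(x),g(y),v)$ of the following kind. The maps $f,g$ are Borel with values in some $\R^m$. The function $H$ is bounded and Lipschitz, and
it vanishes for large $|v|$, uniformly when its first two arguments stay bounded. By Lusin's theorem and the bound on the marginals, the integral of a test function is
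continuous on $\cM$. These integrals generate the topology. The class of test functions is preserved by composition with $\Xi^t$, so $\Xi^t$ acts continuously on $\cM$.

Let $\cJ$ be the set of $\Xi$-invariant probability measures in $\cM$. It is a $G_\delta$ subset of $\cM$, hence a Baire space. Its topology is generated by the test functions in
which $f$ and $g$ depend only on the pasts. To see this, approximate $f$ and $g$ in probability by functions of the pasts at a large time $t$, and compose with $\Xi^{-t}$.

We will produce elements of $\cJ$ by averaging. If $\lambda_k\in\cM$ and $L_k\to\infty$, then every limit point of
\begin{equation}\label{average}
\frac1{L_k}\int_0^{L_k}\Xi^t_*\lambda_k\,dt
\end{equation}
is invariant. By ergodicity, its first two marginals are multiples of $\mu$ and $\mu'$. So if it is nonzero, its normalization belongs to $\cJ$.

\subsection{Coupling on one block}

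The next lemma is the only place where {\bf (H3)} is used. It holds for any two systems satisfying {\bf (H1)}--{\bf (H3)} with the same $V,b,\Sigma$.

\begin{lemma}\label{lemblock}
Let $\lambda\in\cM$ be a probability measure. Let $f,g$ be functions of the pasts, and put $\cF(x,y,v)=(f(x),g(y),v)$. For each $\eps>0$, all large $\ell$ and every state
$(\omega,\omega',v)$, there is a joint law of $x\sim\mu_\omega$, $y\sim\mu'_{\omega'}$ and $z^*\sim\lambda$ such that
\begin{enumerate}
\item[(a)] the law of $(x,z^*)$ does not depend on $(\omega',v)$;
\item[(b)] for all $t\ge0$,
$$\E\big|\cF(\Xi^{\ell+t}(x,y,v))-\cF(\Xi^tz^*)\big|_*\le e(\omega,t)+e'(\omega',t)+\frac{C|v|}{\sqrt\ell},$$
where $C=C(\Sigma)$, $e,e'\geq 0$ and $\int e(\omega,t)\,d\omega+\int e'(\omega',t)\,d\omega'\le3\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample $(x,x^*,\zeta)$ as in {\bf (H3)} for $\bX$ and $f$, conditioned on $p(x)=\omega$. Then $(x^*,\zeta)$ has law $\mu\times\fg_\ell$.
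Sample $z^*=(x^*,y^*,v^*)$ from $\lambda$ conditioned on $x^*$. This gives (a), and $\zeta$ is independent of $z^*$.

Given $z^*$, couple $\zeta$ with $\zeta'\sim\fg_\ell$ so that $\zeta'=\zeta+v-v^*$ outside an event of conditional probability at most $C|v-v^*|/\sqrt\ell$.
For large $\ell$, the total probability of this event is at most $C|v|/\sqrt\ell+\eps$. The pair $(y^*,\zeta')$ has law $\mu'\times\fg_\ell$. So we can sample $y$ from the
coupling in {\bf (H3)} for $\bY$ and $g$, conditioned on $(\omega',y^*,\zeta')$.

If $\zeta'=\zeta+v-v^*$, then the difference of the last coordinates in (b) equals
$$\big(\alpha(x,\ell+t)-\zeta-\alpha(x^*,t)\big)-\big(\beta(y,\ell+t)-\zeta'-\beta(y^*,t)\big).$$
Hence (b) follows from the two instances of {\bf (H3)}.
\end{proof}

\begin{lemma}\label{lemnonempty}
$\cJ$ is not empty.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemblock} with $\lambda=\mu\times\mu'\times\delta_0$, $\eps=1/24$ and $t=0$. Put $N=\ell$ and $t_j=jN$, and let $\Theta_j$ be the indicator of $|v_{t_j}|>\sqrt N$.
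Then \eqref{base} holds with $a=1/4$ and $A=2C+1$. Fix $N$ so large that the bound in Lemma \ref{lemcoup} is at most $1/2$. Let $\lambda_k$ be the law of $(x,y,0)$ under the coupling given by that lemma, and let $L_k=2^kN$.

Choose $K$ so that each of $\sup_{0\le t\le N}|\alpha(\cdot,t)|$ and $\sup_{0\le t\le N}|\beta(\cdot,t)|$ exceeds $K$ with probability less than $1/8$.
Then the measures \eqref{average} give mass at least $1/4$ to the compact set $\{|v|\le\sqrt N+2K\}$. So their limit points are nonzero.
\end{proof}

\subsection{Proof of Proposition \ref{propstable}}

Fix a Borel injection $g_0:\Omega'\to[0,1]$. For $\lambda\in\cJ$ put
$$\Delta(\lambda)=\inf_G\int\big|(g_0(y),v)-G(x)\big|_*\,d\lambda,$$
where $G$ runs over all Borel maps $X\to\R^{1+d}$. One minus the integrand is a test function, so $\Delta$ is upper semicontinuous.

\begin{lemma}\label{lemdense}
For every $\eta>0$, the open set $\{\Delta<\eta\}$ is dense in $\cJ$.
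\end{lemma}

Assume the lemma for the moment. Define $\Delta'$ by exchanging the roles of $\bX$ and $\bY$. By symmetry, Lemma \ref{lemnonempty} and Baire's theorem, some $\lambda\in\cJ$ has
$\Delta(\lambda)=\Delta'(\lambda)=0$. Under $\lambda$, both $v$ and the past of $y$ are functions of $x$. By invariance, so is the past of $\Psi^ty$ for every $t$, and hence so is $y$.
Likewise $x$ is a function of $y$. Thus $\lambda$ is carried by the points $(x,\pi x,-u(x))$, where $\pi$ is an isomorphism of flows. Its invariance means that
$\beta(\pi x,t)=\alpha(x,t)+u(\Phi^tx)-u(x)$. This proves Proposition \ref{propstable}.

\begin{proof}[Proof of Lemma \ref{lemdense}]
Fix $\lambda\in\cJ$, $\eta\in(0,1)$ and test functions $H_i\circ\cF$, $1\le i\le m$, where $|H_i|\le1$ and $\cF=(f,g,v)$ depends only on the pasts and on $v$.
It suffices to find $\lambda'\in\cJ$ with $\Delta(\lambda')\le\eta$ and $|\lambda'(H_i\circ\cF)-\lambda(H_i\circ\cF)|\le2\eta$ for all $i$.
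We may assume that $g_0$ is a component of $g$. Choose $L\ge1$ with $|H_i(z)-H_i(z')|\le L|z-z'|_*$, and put $\eps=\eta/(25L)$.

Approximating $f$ in probability, we may also assume that it involves only finitely many components of the noise in $\bX$. Write
$\bX=\bX^\flat\times B_1\times B_2$, where $B_1$ and $B_2$ are two components not involved in $f$. We use $B_1$ to cut time into blocks and $B_2$ to make random choices.
By Lemma \ref{lembasic}, both $\bX^\flat$ and $\bX^\flat\times B_2$ satisfy the hypotheses.
Let $\lambda^\flat$ be the projection of $\lambda$ to $X^\flat\times Y\times V$. Apply Lemma \ref{lemblock} to $\bX^\flat$, $\bY$ and $\lambda^\flat$, with $\ell$ large, and put $N=\ell/\eps$.

The flow $B_1$ has a cross-section with return times in $[N,N+1]$. Indeed, take a section with return times at least $N(N+1)$ (by \cite{A41} and Rokhlin's lemma), and cut each return interval of length $T$ into
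$\lfloor T/N\rfloor$ equal parts. Let $\dots<t_0\le0<t_1<\dots$ be the times of the visits to this section. Let $U_j$ be the increment of $B_2$ over $[t_j,t_j+1]$, transformed to be uniform on $[0,1]$.

By Lemma \ref{lemblock}(a), the conditional law of $z^*$ given $p(\Phi^Tx^\flat)$ does not involve $(\omega',v)$. Note that $p(\Phi^Tx^\flat)$ determines $\omega$.
Choose a Borel map $Z$ such that, for $T\in[N,N+1]$ and $U$ uniform, $Z(T,p(\Phi^Tx^\flat),U)$ has this conditional law. Put
\begin{equation}\label{zj}
z_j^*=Z\big(t_{j+1}-t_j,\ p(\Phi^{t_{j+1}}x^\flat),\ U_j\big).
\end{equation}
This is a function of the point $x\in X$. Let $G(x)$ be the value of $(g_0,v)$ at $\Xi^{-t_0-\ell}z_0^*$. Then for $t\in[t_j,t_{j+1})$,
$G(\Phi^tx)$ is the value of $(g_0,v)$ at $\Xi^{t-t_j-\ell}z_j^*$.

Now fix the $B_1$ coordinate, and with it the intervals $I_j=[t_j,t_{j+1}]$. On $I_j$, take the coupling of Lemma \ref{lemblock}, started at time $t_j$, and keep only $z^*$ and the two pasts at time $t_{j+1}$.
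By the choice of $Z$, the pair formed by $z^*$ and the final past of $\bX^\flat$ has the same law as the corresponding pair in \eqref{zj}, when $B_2$ is independent of $\bX^\flat$.
We may therefore adjoin the increments of $B_2$ on $I_j$, sampled conditionally on this pair, so that they are independent of the final past of $\bX^\flat$ and $z^*=z_j^*$.
The result is an $I_j$-coupling of $\bX^\flat\times B_2$ and $\bY$.

Let $(x_t,y_t,v_t)$ denote the trajectory. Let $\Theta_j\in\R^{m+1}$ be the average over $t\in I_j$ of the vector with components
$$\tfrac12\big(H_i(\cF(x_t,y_t,v_t))-\lambda(H_i\circ\cF)\big),\quad 1\le i\le m,\qquad\text{and}\qquad\big|(g_0(y_t),v_t)-G(x_t)\big|_* .$$
It is a function of the state at time $t_{j+1}$. For every initial state, $z_j^*$ has the invariant law $\lambda^\flat$. So $\E H_i(\cF(\Xi^tz_j^*))=\lambda(H_i\circ\cF)$ for all $t$.
The first $\ell$ units of time make up at most a fraction $\eps$ of $I_j$, and on the rest Lemma \ref{lemblock}(b) applies. Therefore
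$$\|\E\Theta_j\|_\infty\le\eps+\frac L{|I_j|}\int_0^{|I_j|-\ell}\big(e(\omega,t)+e'(\omega',t)\big)\,dt+\frac{LC|v|}{\sqrt\ell}.$$
Since $r\ge1$, the same lemma gives
$$\E|v_{t_{j+1}}/r|_*\le e(\omega,|I_j|-\ell)+e'(\omega',|I_j|-\ell)+\frac{C|v|}{\sqrt\ell}+\int|v^*/r|_*\,d\lambda(x^*,y^*,v^*).$$
The last integral is less than $\eps/2$ for large $\ell$. Thus \eqref{base} holds with $a=11L\eps$ and $A=1+3LC\eps^{-1/2}$. These constants do not depend on $\ell$.
So for large $\ell$, Lemma \ref{lemcoup} yields couplings with
$$\Big\|\E\,2^{-k}\sum_{j<2^k}\Theta_j\Big\|_\infty\le12L\eps\qquad\text{for all }k.$$

Integrate over the $B_1$ coordinate, and let $\lambda_k$ be the law of $(x_0,y_0,v_0)$. Its first two marginals are $\mu$ and $\mu'$. The average over the blocks $I_0,\dots,I_{2^k-1}$ differs from the
time average over $[0,2^kN]$ by $O(1/N+2^{-k})$. Let $\lambda_\infty$ be a limit point of \eqref{average} with $L_k=2^kN$. If $\ell$ is large enough, then
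$$|\lambda_\infty(H_i\circ\cF)-\lambda(H_i\circ\cF)|\le\eta,\qquad\int\Big(1-\big|(g_0(y),v)-G(x)\big|_*\Big)\,d\lambda_\infty\ge1-\eta .$$
In particular, $\lambda_\infty$ has mass at least $1-\eta$. Its normalization is the required $\lambda'$.
\end{proof}

\section{Removing the noise}\label{seccancel}

\subsection{Relatively Bernoulli extensions}

An automorphism $T$ is \emph{relatively Bernoulli} over its factor $T_1$ if it is isomorphic to $T_1\times S$ over $T_1$, where $S$ is a Bernoulli shift, possibly trivial.
Here ``over $T_1$'' means that the isomorphism commutes with the projections to $T_1$. We use three theorems on ergodic automorphisms.

\begin{enumerate}
\item[(O)] Bernoulli shifts with equal entropy, finite or infinite, are isomorphic \cite{O74}.
\item[(T)] A finite entropy factor of $T_1\times S$ which contains $T_1$ is relatively Bernoulli over $T_1$ \cite{T75}.
\item[(A)] If $T_0$ is a factor of $T$ and $\eps>0$, then there is an intermediate factor $T_1$, with relative entropy less than $\eps$ over $T_0$, over which $T$ is relatively Bernoulli
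\cite[Theorem A]{Au18}.
\end{enumerate}
In (T) we allow $S$ to have infinite entropy. This case reduces to the finite one by approximating a finite generator of the factor, because relatively finitely determined processes are closed
in the relative $\bar d$ metric \cite{T75}.

Given an automorphism $T$ and a function $F=(\tau,\varphi)$ with values in $\R\times V$, where $\tau$ is integrable and $\inf\tau>0$, let $\Susp(T,F)$ be the following $V$-system. The flow is the suspension with roof $\tau$.
The cocycle jumps by $\varphi(x)$ when the orbit reaches $(x,\tau(x))$, and is constant otherwise. A $V$-system with a cross-section is isomorphic to one of this form, with $\varphi(x)=\alpha(x,\tau(x))$.
The extension of $\Susp(T,F)$ lives on the quotient of the triples $(x,s,v)$ by $(x,s,v)\mapsto(Tx,s-\tau(x),v+\varphi(x))$. Consequently, cohomologous functions $F$ give isomorphic systems.

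Let $S_\infty$ be the Bernoulli shift on $[0,1]^\Z$. Cut the noise at the return times and rescale each piece to unit length. The pieces are i.i.d., atomless and independent of $T$. Hence
\begin{equation}\label{noise}
\Susp(T,F)\times\bB\cong\Susp(T\times S_\infty,F)\quad\text{over }\Susp(T,F).
\end{equation}

\begin{lemma}\label{lemrel}
Let $\Phi$ be an ergodic flow of finite entropy with a factor $\Phi_1$. Fix a cross-section of $\Phi_1$. Let $T_1$ be its return map, and let $T$ be the return map of $\Phi$ to its preimage.
The following are equivalent:
\begin{enumerate}
\item[(a)] $T$ is relatively Bernoulli over $T_1$;
\item[(b)] $\Phi\times\bB$ is isomorphic to $\Phi_1\times\bB$ over $\Phi_1$;
\item[(c)] $\Phi$ is a factor of $\Phi_1\times\bB$ over $\Phi_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S\times S_\infty\cong S_\infty$, (a) implies (b) by \eqref{noise}. Clearly (b) implies (c). Finally, (c) implies (a) by \eqref{noise} and (T).
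\end{proof}

In this situation we call $\Phi$ a \emph{Bernoulli extension} of $\Phi_1$. By (b), this relation is transitive and does not depend on the section. By (a), (O) and Abramov's formula,
two Bernoulli extensions of $\Phi_1$ with the same finite entropy are isomorphic over $\Phi_1$.

\begin{lemma}\label{lemsmall}
Let $\bX$ satisfy {\bf (H1)} and have positive entropy, and let $\eps>0$. Then $\bX\cong\Susp(T_1\times S,F)$, where $S$ is Bernoulli, $F$ depends only on the first coordinate, and
$h(\Susp(T_1,F))<\eps$.
\end{lemma}

\begin{proof}
Take a section $A_0$ with return times in $[N,N+1]$, return map $T$ and invariant probability $\nu$, so that $\bX\cong\Susp(T,(\tau,\varphi))$. For $0\le s\le1$ we have
$|\varphi(x)|\le2\sup_{|t|\le N+1}|\alpha(\Phi^sx,t)|$. So $\nu(|\varphi|)\le CN^2$ by {\bf (H1)}. Round $(\tau,\varphi)$ to the nearest integer vector $D_0$. The partition defined by $D_0$ has entropy at most $C\log N$.
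The remainder $E_0$ has $\|E_0\|_\infty\le1/2$, and its last $d_2$ coordinates vanish.

Choose sets $A_0\supset A_1\supset\dots$ such that the map induced on $A_k$ returns to $A_{k+1}$ after two or three steps. This is possible by Rokhlin's lemma, and $\nu(A_k)\le2^{-k}$.
Suppose that $E_k$ is supported on $A_k$ and $\|E_k\|_\infty\le2^{-k-1}$. Move each value of $E_k$ along the orbit to the most recent visit to $A_{k+1}$, and add up.
This gives a function supported on $A_{k+1}$ and cohomologous to $E_k$. Both it and the transfer function are bounded by $3\cdot2^{-k-1}$.
Round it to the nearest vector $D_{k+1}$ in $2^{-k-1}\Z^{d+1}$, and let $E_{k+1}$ be the remainder.

The sum of the transfer functions converges uniformly. Thus $(\tau,\varphi)$ is cohomologous in $\R\times V$ to $F=\sum_{k\ge0}D_k$, whose first coordinate is at least $N-4$.
For $k\ge1$, $D_k$ takes at most $7^{d+1}$ values and vanishes outside $A_k$. So its entropy is $O(k2^{-k})$. Hence the factor $T_0$ generated by $F$ has entropy $O(\log N)$.
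By (A), $T\cong T_1\times S$, where $T_1$ contains $T_0$ and has entropy $O(\log N)$. By Abramov's formula, $h(\Susp(T_1,F))=O(\log N/N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmclass}}

Isomorphic systems have the same entropy. Moreover, the family $\beta(\pi x,t)-\alpha(x,t)$, $t\in\R$, is tight, so {\bf (H2)} shows that they have the same $b$ and $\Sigma$.

Conversely, suppose that $\bX$ and $\bY$ have the same $b$, $\Sigma$ and entropy $h$. By Lemma \ref{lembasic}, $h>0$. Apply Lemma \ref{lemsmall} to both systems with $\eps=\min(1,h/2)$.
After changing the cocycles by coboundaries, $\alpha$ is defined on a factor $\Phi_1$ of $\Phi$ and $\beta$ is defined on a factor $\Psi_1$ of $\Psi$, both of entropy less than $\eps$.

If $h=\infty$, then the shift $S$ has infinite entropy. So (O) and \eqref{noise} give $\bX\cong\bX\times\bB$. The same holds for $\bY$, and Proposition \ref{propstable} finishes the proof.

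Let $h<\infty$. Then $\Phi$ and $\Psi$ are Bernoulli extensions of $\Phi_1$ and $\Psi_1$. Use Proposition \ref{propstable} to identify $\Phi\times\bB$ with $\Psi\times\bB$.
Let $\Upsilon$ be the factor of this flow generated by $\Phi_1$ and $\Psi_1$. Its entropy is less than $h$. The ambient flow is isomorphic to $\Phi_1\times\bB$ over $\Phi_1$, and to $\Psi_1\times\bB$ over $\Psi_1$.
By Lemma \ref{lemrel}(c), $\Upsilon$ is a Bernoulli extension of both $\Phi_1$ and $\Psi_1$.

Both cocycles are defined on $\Upsilon$, and in the ambient flow $\beta-\alpha$ is the coboundary of some $u$. The conditional law of $u$ given $\Upsilon$ is therefore translated by $\beta-\alpha$ along orbits.
Take its smallest median in each coordinate. This is a $V$-valued function on $\Upsilon$ whose coboundary is $\beta-\alpha$. So $\alpha$ and $\beta$ are already cohomologous over $\Upsilon$.

Multiplying a return map of $\Upsilon$ by a suitable Bernoulli shift, we obtain a Bernoulli extension $\Upsilon'$ of $\Upsilon$ with entropy $h$. By transitivity, it is a Bernoulli extension of $\Phi_1$ and of $\Psi_1$.
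Hence it is isomorphic to $\Phi$ over $\Phi_1$, and to $\Psi$ over $\Psi_1$. We conclude that $\bX\cong(\Upsilon',\alpha)\cong(\Upsilon',\beta)\cong\bY$. \qed

\subsection{Proof of Theorem \ref{thmBM}}

The systems $\bX\times\bB$ and $\bW(V,0,\Sigma)$ have infinite entropy, so they are isomorphic by Theorem \ref{thmclass}.
Write $\bX\cong\Susp(T_1\times S,F)$ as in Lemma \ref{lemsmall}, with $\eps<h(\bX)$. Then $S$ is nontrivial. Let $\tilde T(x,v)=(T_1x,v+\varphi(x))$.

The extension of $\bX$ is the suspension over $\tilde T\times S$ with roof $\tau$. By \eqref{noise}, Brownian motion with covariance $\Sigma$ is the suspension over $\tilde T\times S\times S_\infty$ with the same roof.
Since $d\le2$, the latter flow is conservative and ergodic, and hence so is $\tilde T$. The map $z\mapsto\Sigma^{-1/2}z$ makes the covariance standard and sends Lebesgue measure to $(\det\Sigma)^{1/2}$ times itself.
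Thus it remains to show that, up to isomorphism over $\tilde T$, the product $\tilde T\times S$ does not depend on the nontrivial Bernoulli shift $S$.
This is an infinite measure version of the compression formula for Bernoulli extensions (cf.\ \cite[Section 3.4]{BHI18}).

Partition the phase space of $\tilde T$ into sets $E_1,E_2,\dots$ of measure one. By Hopf's equivalence lemma, there are measurable bijections $\theta_j:E_1\to E_j$ which move points along their orbits.
A point of $\tilde T\times S$ consists of a point of $\tilde T$ and an i.i.d.\ labelling of its orbit. Replace this labelling by a new one, which attaches to each point $z\in E_1$ of the orbit the sequence of the old labels of
$\theta_1z,\theta_2z,\dots$, and attaches nothing to the other points. This operation is invertible and commutes with the dynamics. Given the orbit, the new labels are i.i.d.\ with an atomless law,
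so they can be recoded as uniform variables on $[0,1]$. The resulting system does not depend on $S$. \qed

\section{Young towers}\label{sectower}

\subsection{Setup and results}

Let $\mathcal A$ be a finite or countable alphabet. For pasts $\omega=(\dots,a_{-1},a_0)$ and $\bar\omega$, let $s(\omega,\bar\omega)\ge0$ be the number of consecutive most recent letters in which they agree.
A \emph{Gibbs chain} is a stationary process $(a_n)$, with law $\nu$, whose transition probabilities $g(a|\omega)$ are positive and satisfy
$$|\log g(a|\omega)-\log g(a|\bar\omega)|\le C\theta^{s(\omega,\bar\omega)}$$
for some $\theta<1$. It is the natural extension of a Gibbs--Markov map with full branches, read backwards in time. We write $\omega_n=(\dots,a_{n-1},a_n)$ and denote all shifts by $\sigma$.

Let $\cP$ be a finite set. We say that a shift invariant probability measure $m$ on $\cP^\Z$ is \emph{modelled by a Young tower} if the following holds. There are a Gibbs chain and nonempty words $w(a)$ over $\cP$, of
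lengths $R(a)$ with $\nu(R^3)<\infty$, such that $m$ is the law of $\dots w(a_{-1})w(a_0)w(a_1)\dots$ with a stationary origin. That is, $\nu$ is weighted by $R(a_0)$, and the origin is uniform in $w(a_0)$.

Let $F=(\tau,\varphi):\cP^\Z\to\R\times V$ be H\"older with $\tau>0$. It is enough that $F$ be H\"older, with $\inf\tau>0$, on a set of full measure, since every nonempty closed subset of $\cP^\Z$ is a Lipschitz retract.
Let $\hat F$ be the sum of $F$ over the positions of $w(a_0)$. Let $\Gamma$ be the group of those characters $\chi$ of $\R\times V$ for which $\chi(\hat F)$ is a measurable multiplicative coboundary over the chain.
If $\Gamma$ is finite, then its annihilator has the form $\R\times\hat V$, where $\hat V$ has finite index in $V$. We allow $\hat V\ne V$ because the tower need not be a first return tower.

\begin{theorem}\label{thmtower}
Let $\bX=\Susp(\sigma,F)$, where the base carries the measure $m$. Assume that $\Gamma$ is finite and that the extension of $\bX$ by $V/\hat V$ is ergodic. Then $\bX$ is isomorphic to a system satisfying {\bf (H1)}--{\bf (H3)}.
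\end{theorem}

\subsection{Suspensions over Gibbs chains}

In this subsection $F=(\tau,\varphi)\in L^3(\nu)$ is a function of the past of a Gibbs chain. We assume that $\inf\tau>0$ and that $|F(\omega)-F(\bar\omega)|\le C\theta^{s(\omega,\bar\omega)}$ whenever $s(\omega,\bar\omega)\ge1$.
Put $S_nF=\sum_{j=1}^nF(\omega_j)$. The operators
$$P_uk(\omega)=\sum_ag(a|\omega)e^{iu\cdot F(\omega a)}k(\omega a)$$
act on bounded functions which are Lipschitz for the metric $\theta^s$, and they depend on $u$ in a $C^3$ way. We have $P_u^nk(\omega)=\E_\omega(e^{iu\cdot S_nF}k(\omega_n))$.
We recall the following facts from \cite{GH88, AD01}.

\begin{enumerate}
\item[(S1)] For small $u$, $P_u$ has a spectral gap with a simple leading eigenvalue
$\exp(iu\cdot\nu(F)-\frac12u\cdot\hat\Sigma u+O(|u|^3))$, where $\hat\Sigma$ is the asymptotic covariance of $F$. We have $u\cdot\hat\Sigma u=0$ only if $u\cdot F$ is cohomologous to a constant.
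\item[(S2)] $P_u$ has spectral radius less than one unless $e^{iu\cdot F}$ is cohomologous to a constant $c$. In that case
$e^{iu\cdot F(\omega a)}=c\,k(\omega a)/k(\omega)$ for all $\omega$ and $a$, with $k$ Lipschitz and $|k|=1$.
\end{enumerate}

\begin{lemma}\label{lemchain}
Suppose that there is no nontrivial character $\chi$ of $\R\times V$ for which $\chi(F)$ is cohomologous to a constant. Then $\Susp(\sigma,F)$ satisfies {\bf (H1)}--{\bf (H3)}. Here
$b=\nu(\varphi)/\nu(\tau)$, and $\nu(\tau)\Sigma$ is the asymptotic covariance of $\psi=\varphi-b\tau$.
\end{lemma}

\begin{proof}
Let $p$ record the past $\omega_0$ and the height $y\in[0,\tau(\omega_0))$. Then {\bf (H1)} is clear. By (S1), $\hat\Sigma$ and $\Sigma$ are positive definite.
The jump times are $T_n=\tau(\omega_0)-y+S_n\tau$, $n\ge0$. For $T_n\le t<T_{n+1}$, the past at time $t$ is $(\omega_{n+1},t-T_n)$, and $\alpha(x,t)=\varphi(\omega_0)+S_n\varphi$.

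\emph{Proof of {\bf (H2)}.} Let $n(t)$ be the above index and let $n_0=\lfloor t/\nu(\tau)\rfloor$. The event $t<T_0$ has probability $O(1/t)$. Outside it, $\alpha(x,t)-tb-S_{n(t)}\psi$ is bounded in $L^1(\mu)$.
By the spectral gap of $P_0$, $S_nF-n\nu(F)$ is within a bounded distance of a martingale whose increments have bounded conditional variance.
Chebyshev's inequality gives $\mu(|n(t)-n_0|>t^{2/3})=O(t^{-1/3})$. Doob's inequality gives
$$\E\max_{|n-n_0|\le t^{2/3}}|S_n\psi-S_{n_0}\psi|=O(t^{1/3}).$$
So we may replace $\alpha(x,t)-tb$ by $S_{n_0}\psi$ in {\bf (H2)}, at a cost $O(t^{-1/6})$.

By (S1), the characteristic function of $S_n\psi/\sqrt n$ given $\omega_0$ differs from that of $\mathcal N(0,\nu(\tau)\Sigma)$ by $O((1+|u|^3)/\sqrt n)$, uniformly in $\omega_0$.
Convolve both laws with $\mathcal N(0,\rho^2\mathrm{Id})$. The resulting densities differ by $O(\rho^{-d-3}n^{-1/2})$, and both have mass $O(\rho^2)$ outside the ball of radius $1/\rho$.
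Hence the original laws are at $d_{BL}$ distance $O(\rho+\rho^{-2d-3}n^{-1/2})$. Take $\rho=n^{-1/(4d+8)}$.

\emph{Proof of {\bf (H3)}.} By (S1), (S2) and Fourier inversion, the local limit theorem holds for the chain, conditionally on the past. Namely, let $\hat\fg$ be the density of $\mathcal N(0,\hat\Sigma)$.
For every bounded box $D\subset\R\times V$ and every Lipschitz $k\ge0$,
\begin{equation}\label{LLT}
n^{\frac{d+1}2}\,\E_\omega\big(1_D(S_nF-z)\,k(\omega_n)\big)-\hat\fg\Big(\frac{z-n\nu(F)}{\sqrt n}\Big)u_{\R\times V}(D)\,\nu(k)\to0
\end{equation}
uniformly in $\omega$ and in $z\in\R\times V$. We pass to the flow by summing over $n$, as in \cite[Section 3]{DN20}.

Fix $\delta>0$ and $M$ with $\theta^M\le\delta$. A \emph{cell} is a set $[w]\times J$, where $[w]$ prescribes the last $M$ letters and $J\subset[0,\inf_{[w]}\tau)$ is an interval of length at most $\delta$.
Choose finitely many disjoint cells of total measure $1-O(\delta)$. Partition $V$ into translates $Q$ of $[0,\delta)^{d_1}\times\{0\}$. Fix the initial past. The event that $\alpha(x,\ell)\in Q$ and $p(\Phi^\ell x)\in[w]\times J$ contains the
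disjoint events
$$\big\{(T_0,\varphi(\omega_0))+S_nF\in(\ell-J)\times Q,\ \ \omega_{n+1}\in[w]\big\},\qquad n\ge1 .$$
Apply \eqref{LLT} with $k=P_01_{[w]}$, and sum over $|n-\ell/\nu(\tau)|\le K\sqrt\ell$. In the coordinates $(\tau,\psi)$, the main terms form a Riemann sum for the integral of the Gaussian density over its first variable.
Letting $\ell\to\infty$ and then $K\to\infty$, we see that our event has conditional probability at least
$$\fg_\ell(Q)\,\frac{\nu([w])\,|J|}{\nu(\tau)}-o(\ell^{-d/2})=\fg_\ell(Q)\,\mu([w]\times J)-o(\ell^{-d/2}),$$
uniformly for $Q$ within distance $O(\sqrt\ell)$ of $\ell b$.

There are $O(\ell^{d/2})$ such boxes, and they carry all but $\delta$ of the mass of $\fg_\ell$ if the implied constant is large. So for large $\ell$ we can couple $x$, conditionally on $p(x)$, with a pair of law $\fg_\ell\times p_*\mu$,
denoted by $(\zeta,p(x^*))$, as follows. With probability $1-O(\delta)$, the points $\alpha(x,\ell)$ and $\zeta$ lie in the same box, and $p(\Phi^\ell x)$ and $p(x^*)$ lie in the same cell.
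How large $\ell$ must be depends on $p(x)$, but by dominated convergence the overall probability is also $1-O(\delta)$.
Generate the subsequent letters of the two trajectories one by one, using maximal couplings. They all agree outside a further event of probability $C\sum_{j\ge M}\theta^j=O(\delta)$.

On the good event, all subsequent jump times of $\Phi^\ell x$ and $x^*$ differ by $O(\delta)$, and so do the accumulated jumps. Fix $t\ge0$. By stationarity, $t$ is within $O(\delta)$ of a jump time of $x^*$ only with probability $O(\delta)$.
Otherwise $\Phi^{\ell+t}x$ and $\Phi^tx^*$ have the same last $M$ letters, their heights differ by $O(\delta)$, and $\alpha(x,\ell+t)-\zeta-\alpha(x^*,t)=O(\delta)$.
This proves {\bf (H3)} for every $f$ which depends on finitely many letters and is uniformly Lipschitz in the height. Such functions are dense in probability.
\end{proof}

\subsection{Proof of Theorem \ref{thmtower}}

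First we show that the hypotheses descend to factors.

\begin{lemma}\label{lemfactor}
Let $\hat V$ have finite index in $V$. Let $\hat\bX$ be a $\hat V$-system satisfying {\bf (H1)}--{\bf (H3)}, and let $\bX$ be a $V$-system satisfying {\bf (H1)} whose extension by $V/\hat V$ is ergodic.
Let $\pi:\hat X\to X$ be a factor map such that $p\circ\pi$ is a function of $\hat p$ and
$$\alpha(\pi x,t)=\hat\alpha(x,t)+u(\hat\Phi^tx)-u(x),$$
where $u$ is an integrable $V$-valued function of $\hat p$. Then $\bX$ satisfies {\bf (H2)} and {\bf (H3)}.
\end{lemma}

\begin{proof}
In {\bf (H2)}, the coboundary contributes $O(t^{-1/2})$, and passing to a coarser past does not increase the integral, by convexity.

The map $x\mapsto(\pi x,u(x)\bmod\hat V)$ sends $\hat\mu$ to an invariant measure of the $V/\hat V$ extension. This measure projects to $\mu$, so it is absolutely continuous. By ergodicity, it is the product measure.
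Thus $u\bmod\hat V$ is uniform and independent of $\pi$.

Apply {\bf (H3)} in $\hat\bX$ to $(f\circ\pi,u)$, obtaining $x,x^*,\hat\zeta$. Then $\pi x$ and $\pi x^*$ satisfy the inequality in {\bf (H3)}, with $2\eps$ in place of $\eps$, and with $\zeta_1=\hat\zeta+u(x^*)-u(x)$ in place of $\zeta$.
Condition on $(\hat p(x),\pi x^*)$. Then $u(x^*)-u(x)$ is uniform modulo $\hat V$ and independent of $\hat\zeta$. The law of $\hat\zeta$ is asymptotically invariant under translations by $\hat V$.
So the conditional law of $\zeta_1$ is at total variation distance from $\fg_\ell$ tending to zero in probability. A conditional maximal coupling gives $\zeta\sim\fg_\ell$, independent of $(\hat p(x),\pi x^*)$, with
$\mathbb P(\zeta\ne\zeta_1)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtower}]
We make three modifications.

First, $F$ is cohomologous to a H\"older function of the past symbols. For the real coordinates this is Sinai's lemma \cite[Proposition 1.2]{PP90}. The integer coordinates are locally constant, so we just compose them with a power of $\sigma^{-1}$.
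The new roof differs from the old one by the coboundary of a bounded function. Averaging it over sufficiently many backward shifts makes it positive again.
These changes affect neither $\Gamma$ nor the isomorphism class of $\bX$. Now $\bX$ satisfies {\bf (H1)}, with $p$ recording the past symbols and the height.
Also $\hat F$ is a function of $\omega_0$, and $|\hat F|\le CR$. Summing a geometric series, we see that $\hat F$ has the regularity required in Lemma \ref{lemchain}, perhaps with a larger $\theta$.

Second, for $\chi\in\Gamma$ let $k_\chi$ be the function given by (S2) with $c=1$, normalized to equal $1$ at some fixed past. It is unique, so $\chi\mapsto k_\chi(\omega)$ is a character of $\Gamma$.
Thus $k_\chi=\chi(0,k)$, where $k$ takes values in a finite set of representatives of $V/\hat V$. Since the $k_\chi$ are Lipschitz, $k$ depends on finitely many letters. The function
$$F_1(\omega a)=\hat F(\omega a)-(0,k(\omega a)-k(\omega))$$
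takes values in $\R\times\hat V$. By the definition of $\Gamma$, no nontrivial character of $\R\times\hat V$ makes it a coboundary.

Third, group the letters into blocks, with independent lengths equal to $j\geq 1$ with probability $2^{-j}$. The blocks again form a Gibbs chain. The sum $F_2$ of $F_1$ over a block has the required regularity and lies in $L^3$.
Suppose that $\chi(F_2)$ is cohomologous to a constant $c$, and let $k'$ be the corresponding function from (S2). If two pasts differ only in their division into blocks, then the ratio of their $k'$ values is unchanged when we append the same blocks to both.
By continuity this ratio is $1$. So $k'$ depends only on the letters. Comparing one block of two letters with two blocks of one letter, we get $c^2=c$. Hence $c=1$. Blocks of one letter now show that $\chi(F_1)$ is a coboundary, so $\chi$ is trivial on $\R\times\hat V$.

By Lemma \ref{lemchain}, the $\hat V$-system $\hat\bX=\Susp(\sigma,F_2)$ satisfies {\bf (H1)}--{\bf (H3)}. Spelling out the blocks gives a factor map onto $\bX$, and the past in $\hat\bX$ determines the past in $\bX$.
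The cocycles differ by the coboundary of the following function $u$: the value of $k$ just before the current block, plus the sum of the jumps of $\alpha$ since that block began.
It is a function of $\hat p$, and it is bounded by a constant times the number of symbols in the block. So it is integrable, and Lemma \ref{lemfactor} applies.
\end{proof}

\section{Examples}\label{secex}

\subsection{Axiom A flows}

Let $\Phi$ be a $C^2$ Axiom A flow restricted to a basic set which is not a single orbit, and let $\mu$ be the equilibrium state of a H\"older potential. Let the first $d_1$ coordinates of $\alpha$ be ergodic integrals of H\"older observables.
Let the last $d_2$ coordinates record the displacement in a $\Z^{d_2}$ cover of the manifold. We call $\alpha$ \emph{aperiodic} if the equation
$$\chi(t,\alpha(x,t))=k(\Phi^tx)/k(x)$$
has no measurable solution with $|k|=1$ for any nontrivial character $\chi$ of $\R\times V$. For $d=1$ this corresponds to cases {\bf (A)} and {\bf (B)} of \cite{DN20}. Since we allow a drift, case {\bf (C)} of that paper is
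included as well, after subtracting a constant from the observable. These are the three cases in which the MLCLT is established there. Geodesic flows on connected $\Z^d$ covers of compact negatively curved manifolds give aperiodic examples (see \cite{DNP22}).

\begin{proposition}\label{propAxA}
Theorems \ref{thmclass} and \ref{thmBM} apply to all aperiodic extensions of this kind. In particular, two of them with the same $V$ are equivariantly isomorphic if and only if they have the same entropy, drift and covariance.
\end{proposition}

\begin{proof}
By \cite{BR75}, the system is isomorphic to $\Susp(\sigma,F)$ over a mixing subshift of finite type with a Gibbs measure, where $F$ is H\"older. Cut the symbolic sequence after each occurrence of a fixed symbol.
The resulting words form a Gibbs chain, and their lengths have exponential tails. This chain is a cross-section of the flow, so $\Gamma$ is trivial by aperiodicity. Now apply Theorem \ref{thmtower}.
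\end{proof}

\subsection{Sinai billiard flows with finite horizon}

Consider a $\Z^2$-periodic configuration of disjoint closed convex scatterers in the plane, finitely many per period, with $C^3$ boundaries of positive curvature. We assume that the horizon is finite: every line meets the interior of a scatterer.
The \emph{Lorentz gas} is the billiard flow with unit speed outside the scatterers. It is the $\Z^2$ extension of the Sinai billiard flow $\Phi$ on the torus. We normalize the Liouville measure to give mass one to a period cell.
By time reversal, the drift is zero. The diffusion matrix $\Sigma$ is positive definite \cite{BSC91}. Let $h$ be the entropy of $\Phi$.

\begin{proposition}\label{propLorentz}
\begin{enumerate}
\item[(a)] Two such Lorentz gases are conjugate by a measure preserving map commuting with $\Z^2$ if and only if they have the same $h$ and $\Sigma$. Each is also conjugate in this way to every $\Z^2$ extension from Proposition \ref{propAxA} with
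the data $(h,0,\Sigma)$.
\item[(b)] Every such Lorentz gas, with its Liouville measure multiplied by $(\det\Sigma)^{-1/2}$, is isomorphic to the time shift of standard planar Brownian motion with Lebesgue initial distribution.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorems \ref{thmclass} and \ref{thmBM}, it suffices to check the assumptions of Theorem \ref{thmtower}. The system is $\Susp(T,(\tau,\kappa))$, where $T$ is the collision map, $\tau$ is the free path, and $\kappa\in\Z^2$ is the change of cell.

Let $\cP$ be the finite partition of the collision space into the connected components of the complement of the singularities of $T$ and $T^{-1}$. The interiors of the elements of $\bigvee_{|j|\le n}T^{-j}\cP$ are connected and, by uniform hyperbolicity,
exponentially small in $n$ \cite[Sections 2.1 and 3]{BD20}. On each element of $\cP$, $\tau$ is H\"older and $\kappa$ is constant. So coding by itineraries is an isomorphism, and it makes $(\tau,\kappa)$ a H\"older function on a set of full measure in $\cP^\Z$.

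Young's construction \cite{Y98} applies to $T^{-1}$ by time reversal. It gives a set with hyperbolic product structure, which we take inside one element of $\cP$, and a Markov return to it with exponential tails. The quotient of this return is a Gibbs--Markov map with full branches,
and each branch determines the itinerary up to the return. Thus the law of the itinerary is modelled by a Young tower.

Suppose that $e^{i(u_0\hat\tau+u\cdot\hat\kappa)}$ is a coboundary over the chain. By (S2) and Sinai's lemma, the transfer function is uniformly continuous. Take two sequences of letters and the two further sequences obtained by exchanging their futures.
They code the vertices of a quadrilateral bounded by stable and unstable manifolds. Form the alternating product of the cohomological equation along the four orbits. The transfer function cancels in the limit. So does $\kappa$, since the orbits have the same itineraries in pairs,
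both in the future and in the past. What remains is $e^{iu_0D}=1$, where $D$ is the temporal distance. Now $|D|$ is the area of the quadrilateral with respect to the invariant area form of $T$ \cite[Section 6.11]{CM06}. This area takes arbitrarily small positive values, so $u_0=0$.

Thus $\Gamma$ is a subgroup of the torus dual to $\Z^2$. If it were infinite, it would accumulate at $0$, and (S1) would force the asymptotic covariance of $\kappa$ to be degenerate. This covariance is a positive multiple of $\Sigma$. So $\Gamma$ is finite.
Finally, the extension of $\Phi$ by $\Z^2/\hat V$ is a Sinai billiard flow on the torus $\R^2/\hat V$, which is ergodic \cite{S70}.
\end{proof}

\end{document}
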